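\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[parfill]{parskip}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Chat}{\widehat{\mathbb{C}}}
\newcommand{\Rhat}{\widehat{\mathbb{R}}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\sm}{\smallsetminus}
\newcommand{\slt}{\mathfrak{sl}_2}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}

\begin{document}

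\title{Piecewise geodesic curves and the classification of real opers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A real oper is a complex projective structure with regular singularities whose holonomy preserves a circle. We prove that on any hyperbolic Riemann surface of finite type, a real oper with cone angles smaller than $2\pi$ is determined by its local exponents and the isotopy class of its real locus. We also determine exactly which exponents and isotopy classes occur. This proves the classification conjectured by Gaiotto and Teschner in this range of angles, and we show that uniqueness fails for angles slightly larger than $2\pi$. As a special case, each relative isotopy class of Jordan curves through $n$ points contains exactly one piecewise geodesic curve with prescribed spiraling rates. The smooth case of this statement is due to Bonk, Junnila, Rohde and Wang. We deduce that the minimal Loewner energy is a real analytic K\"ahler potential on Teichm\"uller space.
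\end{abstract}

\section{Introduction}

\subsection{Main results}

Let $\Sigma$ be a Riemann surface of genus $g$ with $n$ punctures, where $2g-2+n>0$. A \emph{real oper} on $\Sigma$ is a complex projective structure whose Schwarzian has at most double poles at the punctures and whose holonomy preserves $\Rhat=\R\cup\{\infty\}$. Its \emph{real locus} $\Lambda\subset\Sigma$ is the set of points that develop into $\Rhat$. Real opers form the spectral side of the analytic Langlands correspondence \cite{EFK}, and Gaiotto and Teschner conjectured that they are classified by the topology of $\Lambda$ \cite[Sec.\,4.1.3 and Appx.\,A.1]{GT}. We take the conjecture in the form discussed in \cite[Sec.\,1.2]{BJRW}, where the leading coefficient $(1-\theta_p^2)/2$ of the pole is prescribed at each puncture $p$.

Bonk, Junnila, Rohde and Wang \cite[Thm.\,3.1]{BJRW} proved the conjecture when $g=0$, every $\theta_p$ equals $1$, and $\Lambda$ closes up to a Jordan curve through the punctures. These curves are the $C^1$ \emph{piecewise geodesic} curves: each arc between consecutive punctures is a hyperbolic geodesic in the complement of the other arcs. They anticipated that uniqueness should extend to spiraling curves with given spiraling rates, and to other real loci.

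We treat every genus and every real locus. As explained in Section~\ref{sec:prelim}, a puncture of a real oper is of one of four kinds. At a \emph{vertex}, $m\ge1$ arcs of $\Lambda$ end, and $\theta_p=m/2+\ii s$, where $s\in\R$ measures their spiraling. At a \emph{ring point}, closed curves of $\Lambda$ accumulate, and $\theta_p$ is imaginary. Otherwise $\Lambda$ stays away from $p$, which is a \emph{cusp} ($\theta_p=0$) or a \emph{cone point} of angle $2\pi\theta_p>0$. Our main result (Theorem~\ref{thm:main}) is the following.

\begin{quote}\itshape
Prescribe any finite system $\Gamma$ of disjoint essential arcs and closed curves on $\Sigma$, and any exponents compatible with $\Gamma$ for which the cone angles are smaller than $2\pi$. Then exactly one real oper has these exponents and has real locus isotopic to $\Gamma$, up to curves encircling single punctures. The only exception is the empty system on the sphere, for an explicit polytope of cone angles, where there is none. Every real oper with cone angles smaller than $2\pi$ arises in this way.
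\end{quote}

The real oper depends real analytically on the complex structure and on the exponents. The proof also shows that grafting by $\pi$ along any such system is a homeomorphism of the Teichm\"uller space $T_{g,n}$ (Corollary~\ref{cor:graft}).

In Section~\ref{sec:jordan} we return to Jordan curves. Corollary~\ref{cor:jordan} gives existence and uniqueness of piecewise geodesic curves with arbitrary spiraling rates. Theorem~\ref{thm:kahler} shows that the minimal Loewner energy is real analytic and strictly plurisubharmonic on $T_{0,n}$, and identifies the resulting K\"ahler metric.

Section~\ref{sec:sharp} shows that the bound $2\pi$ is optimal. For every $N$, a single cone point of angle slightly larger than $2\pi$ allows $N$ different real opers with equal exponents and isotopic real loci, already on the five-punctured sphere (Theorem~\ref{thm:sharp}). So the conjecture is false without a restriction on the angles.

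\subsection{Comments and discussions}

For closed surfaces, the classification goes back to Goldman \cite{Go}, Faltings \cite{Fa} and Tanigawa \cite{Ta}, and it follows from the theorem of Scannell and Wolf \cite{SW} that grafting is a homeomorphism of Teichm\"uller space. For an empty real locus it is the existence and uniqueness of hyperbolic cone metrics \cite{He}; for ring points, compare \cite{Mo}. Grafting coordinates on spaces of singular projective structures are constructed in \cite{CS,GG}, but the complex structure is not prescribed there. The interior of our exceptional polytope is the range of angles in which the sphere carries a spherical cone metric instead \cite{Tr,LT}.

Our proof is a continuity argument, and does not use the subharmonic function of \cite{BJRW}. The scheme of local rigidity followed by properness is that of \cite{Ta,SW}, and deformation of the cone angles is used in \cite{LT}. The identity behind local rigidity is a form of Faltings' transversality argument \cite{Fa}, which Dimakis and Wentworth \cite{DW} recently extended to higher rank on closed surfaces. Here we have to control its boundary terms at all four kinds of punctures. The main new step is compactness. A large Schwarzian forces the real locus to follow a trajectory foliation, an idea familiar from WKB analysis (compare \cite{Du}). We show by a Sturm comparison along the real locus that its strands cannot turn back, so that its isotopy class must become complicated. Both steps use that the cone angles are smaller than $2\pi$.

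We do not treat irregular singularities, and we do not classify real opers with cone angles larger than $2\pi$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Real opers}

Write $\Sigma=X\sm P$ with $X$ compact and $|P|=n\ge0$, and let $d=3g-3+n$. An \emph{oper} is a projective structure on the Riemann surface $\Sigma$ whose charts $f$ satisfy
\[
q:=\mc S[f]=\frac{1-\theta_p^2}{2z^2}+O(1/z)
\]
in a coordinate $z$ centered at $p$, for each $p\in P$. Here $\mc S$ is the Schwarzian derivative. We normalize the \emph{exponent} $\theta_p$ so that $\Re\theta_p>0$ or $\theta_p\in\ii\R_{\ge0}$. The opers with given exponents form an affine space over $Q(\Sigma)\cong\C^d$, the space of holomorphic quadratic differentials on $\Sigma$ with at most simple poles at $P$.

We regard $\PGL(2,\R)$ as the stabilizer of $\Rhat$ in $\PSL(2,\C)$. A \emph{real oper} is an oper together with a developing map whose holonomy lies in $\PGL(2,\R)$, taken up to post-composition with $\PGL(2,\R)$. The local branches of these developing maps are the \emph{real charts}. The real locus $\Lambda$ is a properly embedded analytic $1$-manifold in $\Sigma$. Its components are called \emph{edges}, and those of $\Sigma\sm\Lambda$ are called \emph{faces}. The holonomy lies in $\PSL(2,\R)$ exactly when every transverse closed curve crosses $\Lambda$ an even number of times. Our results therefore include the classification for $\PSL(2,\R)$.

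For a real chart $f$ we put
\[
\Psi=\frac{\Im f}{|f'|}.
\]
A change of real chart affects at most the sign of $\Psi$, and $\rho=1/|\Psi|$ is the density of a conformal metric of curvature $-1$ on $\Sigma\sm\Lambda$. We can write $f=u_1/u_2$, where $u_1,u_2$ solve
\begin{equation}\label{eq:ode}
u''+\tfrac12qu=0
\end{equation}
and have Wronskian $1$. Then $\Psi=\Im(u_1\overline{u_2})$, and hence
\begin{equation}\label{eq:Psi}
\Psi_{\bar z\bar z}+\tfrac12\bar q\,\Psi=0,\qquad \Psi_z\Psi_{\bar z}-\Psi\Psi_{z\bar z}=\tfrac14 .
\end{equation}

\subsection{Local models at the punctures}\label{sub:local}

Fix $p\in P$ and write $\theta=\theta_p$. Equation \eqref{eq:ode} has the Frobenius solution $u_\theta=z^{(1+\theta)/2}a_\theta(z)$, where $a_\theta(0)=1$ and $a_\theta$ is holomorphic in $z$ and in the parameters of the equation. The same holds for $u_{-\theta}$ unless $\theta$ is a positive integer.

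Suppose that $\Re\theta>0$. The chart $\int u_\theta^{-2}\,\dd z$ tends to $\infty$ as $z\to0$ with bounded argument. So every branch $f$ of a developing map has a limit $\xi_p$, which depends holomorphically on the parameters. If $\xi_p=\infty$, then
\begin{equation}\label{eq:asym}
f'(z)=z^{-1-\theta}h(z),\qquad f(z)=-\theta^{-1}h(0)\,z^{-\theta}\,(1+o(1)),
\end{equation}
with $h$ holomorphic and $h(0)\neq0$. This holds for bounded $\arg z$, locally uniformly in the parameters. The local holonomy is then $w\mapsto\ee^{-2\pi\ii\theta}w+b$.

For a real oper, we call $p$ a \emph{vertex} if $\Re\theta>0$ and $\xi_p\in\Rhat$. In this case $\ee^{-2\pi\ii\theta}$ is real, so $\theta=m/2+\ii s$ with an integer $m\ge1$ and $s\in\R$. In a suitable coordinate and a suitable real chart,
\begin{equation}\label{eq:model}
f=z^{-\theta}\qquad\text{or}\qquad f=z^{-m/2}+\frac{b}{2\pi\ii}\log z\quad(m\text{ even},\ s=0,\ b\in\R).
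\end{equation}
Indeed, for $\theta\notin\Z$ we can make $b=0$ by a real translation, and for $\theta\in\Z$ we use the normal form of the meromorphic differential $\dd f$. Thus $m$ ends of edges meet at $p$. They divide a neighborhood of $p$ into $m$ \emph{corners}, each of which is mapped conformally onto a neighborhood of $\infty$ in a half-plane.

Conversely, glue $m$ such half-neighborhoods cyclically along their boundary rays by real affine maps. Developing the chain of half-neighborhoods shows that the resulting germ depends only on $m$ and on the total holonomy $w\mapsto aw+b$, where $(-1)^ma>0$. Up to real affine conjugation, the models \eqref{eq:model} realize all of these. Hence \emph{every such gluing produces a vertex, and $s=0$ if and only if $|a|=1$.}

If $\Re\theta>0$ and $\xi_p\notin\Rhat$, the local holonomy is a rotation in $\PSL(2,\R)$. Then $\theta$ is real and $(f-\xi_p)/(f-\overline{\xi_p})=z^\theta$ in a suitable coordinate, so $p$ is a \emph{cone point} of $\rho$ of angle $2\pi\theta$. The remaining cases are \emph{cusps} ($\theta=0$) and \emph{ring points} ($\theta\in\ii\R_{>0}$).

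We call $p$ \emph{free} if it is a cusp, a ring point, or a cone point of angle smaller than $2\pi$. Equivalently, $\theta^2\in(-\infty,1)$ and the local holonomy lies in $\PSL(2,\R)$. This holonomy is never the identity. At a free puncture we use the \emph{normal coordinate} $z\,(a_\theta/a_{-\theta})^{1/\theta}$, again denoted by $z$. It depends holomorphically on $\theta^2$ and on the other parameters, also at $\theta=0$, and in this coordinate $q=(1-\theta^2)/(2z^2)$. In the coordinate $\zeta=\log z$, the function $\Psi$ is a $2\pi\ii$-periodic Hermitian form in $\ee^{\pm\theta\zeta/2}$ (in $1,\zeta$ if $\theta=0$). Therefore
\begin{equation}\label{eq:free}
\Psi=\psi(\Re\zeta),\qquad \psi''=\theta^2\psi,\qquad \psi'^2-\psi\psi''=1 .
\end{equation}
So near $p$ the real locus consists of circles $|z|=\text{const}$, and these accumulate at $p$ exactly when $p$ is a ring point.

\subsection{Systems of curves and marked real opers}\label{sub:families}

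A \emph{system} is a finite, possibly empty, disjoint union of simple closed curves in $\Sigma$ and of simple arcs that run from puncture to puncture. A closed curve is \emph{essential} if it bounds neither a disc nor a once-punctured disc. An arc is essential if it does not cut off a monogon without punctures. A system is essential if all its components are; parallel components are allowed. The \emph{reduced real locus} $\Lambda^\circ$ is obtained from $\Lambda$ by deleting the closed edges that bound once-punctured discs. By the local models it is a system.

Fix a subset $V\subset P$ and integers $m_p\ge1$ for $p\in V$. We consider real opers for which each $p\in V$ is a vertex with $m_p$ ends and all other punctures are free. Their exponents range over
\[
\Theta=\R^V\times(-\infty,1)^{P\sm V},
\]
with coordinates $s_p=\Im\theta_p$ for $p\in V$ and $\theta_p^2$ for $p\notin V$. Marked opers form a real analytic affine bundle over $\mc B=T_{g,n}\times\Theta$. Their developing maps form a real analytic bundle $\mc D\to\mc B$, whose fibers are complex manifolds of dimension $d+3$. We identify nearby marked surfaces by diffeomorphisms that are conformal near $P$ and $C^\infty$-close to being conformal elsewhere.

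Let $\widehat{\mc R}\subset\mc D$ be the closed subset on which the holonomy lies in $\PGL(2,\R)$, the points $\xi_p$ with $p\in V$ lie in $\Rhat$, and the local holonomies at $P\sm V$ lie in $\PSL(2,\R)$. The space of marked real opers is $\mc R=\widehat{\mc R}/\PGL(2,\R)$, and we denote its projection by $\Pi\colon\mc R\to\mc B$.

\begin{lem}\label{lem:stable}
The isotopy class of $\Lambda^\circ$ is locally constant on $\mc R$. Along a path in $\mc R$ on which a free puncture $p$ is never a ring point, the number of closed edges encircling $p$ alone is constant.
\end{lem}

\begin{proof}
On compact subsets of $\Sigma$, the real locus is a regular zero set of $\Psi$, so it moves by an isotopy. At a vertex, \eqref{eq:asym} gives $zf'/f\to-\theta$, locally uniformly on $\mc R$. Hence, in a disc of locally fixed radius, $\Lambda=\{\arg f\in\pi\Z\}$ is transverse to all circles $|z|=r$, and so consists of $m_p$ arcs running monotonically to $p$. At a free puncture, choose a circle of the normal coordinate on which $\Psi\neq0$. By \eqref{eq:free}, the edges inside it are concentric circles. If $\theta^2\ge0$, then $\psi(x)=\pm\theta^{-1}\sinh(\theta(x-x_0))$, read as $\pm(x-x_0)$ for $\theta=0$, and $x_0$ varies continuously. So a disc of locally fixed radius misses $\Lambda$.
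\end{proof}

Thus the set $\mc R_\Gamma$ of real opers with $\Lambda^\circ$ isotopic to a given system $\Gamma$ is open and closed in $\mc R$.

\section{Existence and uniqueness of real opers}\label{sec:main}

This section is devoted to the classification. When all exponents are real, we write $\kappa_p=1-\theta_p$.

\begin{thm}\label{thm:main}
Let $\Gamma$ be an essential system on $\Sigma$ with $m_p$ ends at $p\in P$, and let
\[
\theta_p\in\tfrac12m_p+\ii\R\quad\text{if }m_p>0,\qquad\quad\theta_p\in[0,1)\cup\ii\R_{>0}\quad\text{if }m_p=0.
\]
\begin{enumerate}[label=\textup{(\roman*)}]
\item Exactly one real oper on $\Sigma$ has these exponents and has $\Lambda^\circ$ isotopic to $\Gamma$, with the following exception. There is none if $\Gamma=\emptyset$, $g=0$, all exponents are real, and
\begin{equation}\label{eq:K}
2\max_p\kappa_p\le\sum_p\kappa_p\le2 .
\end{equation}
\item This real oper depends real analytically on the point of $\mc B$.
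\item The set $\Lambda\sm\Lambda^\circ$ consists only of curves around ring points, unless $\Gamma=\emptyset$, $g=0$, all exponents are real, and $\sum\kappa_p<2\max\kappa_p$. In that case $\Lambda$ is a single curve around the puncture with the largest $\kappa_p$.
\end{enumerate}
Every real oper on $\Sigma$ whose cone angles are smaller than $2\pi$ is obtained in this way.
\end{thm}

Let $K\subset\Theta$ be the set of real exponents satisfying \eqref{eq:K} if $g=0$ and $V=\emptyset$, and let $K=\emptyset$ otherwise. Let $K^\circ\subset K$ be the subset on which both inequalities are strict.

We will show that $\Pi$ is a local diffeomorphism, and that its restriction to $\mc R_\Gamma$ is proper, except possibly over $K\sm K^\circ$. It is then a covering map. We count its sheets over the origin of $\Theta$, where all real opers come from grafting. Until the end of the proof, $\Gamma$ is not assumed to be essential.

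\subsection{The projection is a local diffeomorphism}

A dot denotes the derivative at $0$ with respect to a real parameter $\tau$. A path of M\"obius maps, or of points, is \emph{real to first order} if it is tangent to $\PGL(2,\R)$, or to $\Rhat$, at $\tau=0$.

\begin{lem}\label{lem:W}
Let $f_\tau$ be a smooth family of developing maps of opers on a punctured disc, all with the same exponent. Suppose that $f_0$ defines a real oper with a vertex or a free puncture, and that the local holonomy, and at a vertex also $\xi_p$, is real to first order. Then
\[
W=\Psi\dot\Psi_{\bar z}-\dot\Psi\Psi_{\bar z}
\]
is a single-valued vector field, $W_{\bar z}=-\frac12\overline{\dot q}\,\Psi^2$, and $W(z)\to0$ as $z\to0$.
\end{lem}

\begin{proof}
The expression $W=\Psi^2(\dot\Psi/\Psi)_{\bar z}$ transforms as a vector field. Post-composing $f_\tau$ with M\"obius maps that are real to first order multiplies $\Psi$ and $\dot\Psi$ by the same sign, so $W$ is single-valued. The formula for $W_{\bar z}$ follows by differentiating the first equation of \eqref{eq:Psi} in $\tau$.

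For the limit we use $\zeta=\log z$, with $\Im\zeta$ bounded. At a vertex we may assume that $\xi_p=\infty$ for all $\tau$. By \eqref{eq:asym}, the functions $f$ and $\dot f$ and their $\zeta$-derivatives are $O(|\ee^{-\theta\zeta}|)$, while $|f_\zeta|\asymp|\ee^{-\theta\zeta}|$. So $W$ is bounded in the coordinate $\zeta$, and is $O(|z|)$ in the coordinate $z$.

At a free puncture, $f_\tau=M_\tau\circ f_0\circ z_\tau$, where $z_\tau$ is the normal coordinate of $f_\tau$, $z_0=z$, and $M_\tau$ is M\"obius with $M_0=\Id$. Write $\dot M=v_1+\ii v_2$ with $v_1,v_2\in\slt(\R)$. The field $v_1$ does not contribute to $\dot\Psi$. By hypothesis $v_2$ commutes with the local holonomy, so $f_0^*v_2$ is a multiple of $\partial_\zeta$. Hence $\dot\Psi$ is the Lie derivative of $\Psi$ along a field $\beta\,\partial_\zeta$, where $\beta$ is a holomorphic function of $z$ near $0$. In the coordinate $\zeta$ this reads
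\[
\dot\Psi=\psi'\Re\beta-\psi\Re\beta_\zeta .
\]
By \eqref{eq:free}, the constant term of $\beta$ contributes a constant to $W$, and the other terms contribute $O\big(|z|(\psi^2+\psi'^2)\big)$. In the coordinate $z$ we obtain
\[
W=O\big(|z|+|z|^{2-2\Re\theta}\log^2|z|\big),
\]
which tends to $0$ because $\Re\theta<1$.
\end{proof}

\begin{lem}\label{lem:aut}
Let $f\in\widehat{\mc R}$. If a vector field $v\in\slt(\C)$ on $\Chat$ commutes with the holonomy and vanishes at $\xi_p$ for every $p\in V$, then $v=0$.
\end{lem}

\begin{proof}
The field $f^*v$ descends to a holomorphic vector field on $\Sigma$. It is $O(|z|)$ at a vertex by \eqref{eq:asym}, and it is a multiple of $z\partial_z$ at a free puncture. So it extends to $X$ and vanishes on $P$. Since $2g-2+n>0$, it is zero.
\end{proof}

\begin{prop}\label{prop:local}
The space $\mc R$ is a real analytic manifold, and $\Pi$ is a local diffeomorphism.
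\end{prop}

\begin{proof}
We work near a given $f\in\widehat{\mc R}$. For $p\notin V$, let $\mc C_p$ be the set of M\"obius maps $C\neq\Id$ with $\tr C=2\cos\pi\theta_p$. Here we use the local branch of the trace for which the local holonomies of nearby opers satisfy this equation. For $p\in V$, let $\mc C_p$ be the set of pairs $(C,\xi)$ such that $C$ fixes $\xi$ with multiplier $\ee^{2\pi\ii\theta_p}$. Each $\mc C_p$ is a complex surface that depends analytically on $\theta\in\Theta$ and is invariant under complex conjugation. The holonomies of standard generators, together with the points $\xi_p$, define an analytic map from $\mc D$ to the sets
\[
\mc M_\theta=\Big\{C_1\cdots C_n\prod_{i=1}^g[A_i,B_i]=\Id\Big\}\subset\prod_p\mc C_p\times\PSL(2,\C)^{2g}.
\]

We first check that the product defining $\mc M_\theta$ is a submersion at the given point. Let $v\in\slt(\C)$ be orthogonal, for the Killing form, to the image of its differential. Conjugating $C_1$ produces all vectors in $(1-\Ad C_1)\slt(\C)$, so $v$ commutes with $C_1$. The same then follows for $C_2,\dots,C_n$ in turn. Varying $A_i$ and $B_i$ next shows that $v$ commutes with $A_iB_iA_i^{-1}$ and $A_iB_iA_iB_i^{-1}A_i^{-1}$, and hence with $A_i$ and $B_i$. If $p\in V$ and $C_p\ne\Id$, it follows that $v(\xi_p)=0$. If $C_p=\Id$, we can vary $C_p$ through parabolic maps fixing $\xi_p$, and orthogonality again gives $v(\xi_p)=0$. So $v=0$ by Lemma~\ref{lem:aut}.

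Thus the $\mc M_\theta$ form an analytic family of complex manifolds of dimension $2d+3$. The fixed set $\mc M_\theta^\R$ of complex conjugation is a submanifold of real codimension $2d+3$, and locally $\widehat{\mc R}$ is the preimage of these submanifolds.

Let $\dot f$ be tangent to the fiber of $\mc D$, and suppose that its image is tangent to $\mc M_\theta^\R$. Then $\dot q\in Q(\Sigma)$, and $W$ is a vector field on all of $\Sigma$. Apply Stokes' theorem to the $1$-form $\dot q\,W\,\dd z$. Since $\dot q$ has at most simple poles, the boundary terms vanish by Lemma~\ref{lem:W}, and we get
\[
\int_\Sigma|\dot q|^2\,\Psi^2=0 .
\]
So $\dot q=0$, and $\dot f=(v_1+\ii v_2)\circ f$ with $v_1,v_2\in\slt(\R)$. The field $v_2$ commutes with the holonomy and vanishes at the points $\xi_p$, $p\in V$. Hence $v_2=0$.

These vectors $\dot f$ therefore form a space of dimension $3$. The fiber of $\mc D$ has real dimension $2d+6$, so it is mapped transversally to $\mc M_\theta^\R$. By the implicit function theorem, $\widehat{\mc R}$ is an analytic manifold that submerses onto an open subset of $\mc B$ with $3$-dimensional fibers. Dividing by the free and proper action of $\PGL(2,\R)$ completes the proof.
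\end{proof}

\subsection{A comparison along the edges}

Let $\Omega$ be a face of a real oper in $\mc R$ with $\Lambda\ne\emptyset$. Let $\Omega^*$ be obtained from $\Omega$ by filling in its cone points and cusps, and let $\rho^*$ be the complete hyperbolic metric of $\Omega^*$. We attach the edges to $\Omega^*$ as a border, counting the two sides of an edge separately. The universal cover of this bordered surface is the union of $\HH$ and an open subset of $\Rhat$. Let $F$ denote the multivalued inverse of the covering map. It is a developing map of $\rho^*$, and extends across the edges by reflection.

\begin{lem}\label{lem:compare}
Suppose that a real chart $f$ and a branch of $F$ agree to second order at a point $x$ of an edge of $\Omega$. Continue both along the edge from $x$, in either direction. If $f$ takes a value $k$ times along some initial path, then $F$ takes this value at least $k$ times along the same path.

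If $\Omega^*$ is a disc, the same holds when $\rho^*$ is replaced by the complete hyperbolic metric on $\Omega^*$ that retains one of the cone points of $\rho$, with its angle.
\end{lem}

\begin{proof}
We claim that $\rho^*\le\rho$. The function $u=\log(\rho^*/\rho)$ satisfies $\Delta u=\rho^{*2}-\rho^2$, so $u^+$ is subharmonic in $\Omega$. At a filled point $u\to-\infty$, because the cone angles are smaller than $2\pi$. At a retained cone point $u$ is bounded, so the singularity of $u^+$ is removable. Each point of an edge, and each corner, has a one-sided neighborhood $U\subset\Omega$ that a real chart maps conformally onto a half-disc. The hyperbolic metric $\rho_U$ satisfies $\rho^*\le\rho_U$, and $\rho_U/\rho\to1$ at that point. The claim follows from the maximum principle.

Locally $G=F\circ f^{-1}$ is real on the real axis, and Taylor expansion gives
\[
\frac{\Im G(t+\ii y)}{|G'(t+\ii y)|}=y+\tfrac13\,\mc S[G](t)\,y^3+O(y^5).
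\]
By the claim, the left side is at least $y$ for small $y>0$. So $\mc S[G]\ge0$, and hence $\mc S[F]\ge\mc S[f]$ in an analytic parameter along the edge. The points at which $f$ and $F$ take a given value are the zeros of solutions of $u''+\frac12\mc S[f]u=0$ and of $u''+\frac12\mc S[F]u=0$ with the same initial data at $x$. The lemma now follows from Sturm's comparison theorem.
\end{proof}

A first consequence will take care of the exceptional exponents.

\begin{lem}\label{lem:exceptional}
Suppose that $g=0$, that all punctures are cone points of angle smaller than $2\pi$, and that some edge is not essential. Then $\Lambda$ is a single curve, and it encircles a puncture at which $\theta_p$ is smallest.
\end{lem}

\begin{proof}
An innermost inessential edge $\ell$ bounds a face that is a disc with at most one cone point $p$. Put $\theta=\theta_p$, or $\theta=1$ if there is no cone point. By the maximum principle, $\rho$ is the pull-back of the hyperbolic metric of the unit disc by $z^\theta$, where $z$ is a uniformizing coordinate of this face. So $f$ has rotation number $\theta$ along $\ell$, meaning that it turns around $\Rhat$ on average $\theta$ times per circuit.

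Let $\Omega$ be the face on the other side of $\ell$. By Lemma~\ref{lem:compare}, $F$ has rotation number at least $\theta>0$. If $\Omega^*$ were not a disc, $F$ would be injective on a lift of $\ell$ and would have rotation number $0$. So $\Omega^*$ is a disc and $\Lambda=\ell$. The second part of Lemma~\ref{lem:compare} gives $\theta\le\theta_{p'}$ for every puncture $p'\in\Omega^*$. In particular $\theta<1$, so $p$ exists.
\end{proof}

\subsection{Compactness}

\begin{lem}\label{lem:bounded}
If $Z_j\in\mc R_\Gamma$ and $\Pi(Z_j)$ converges in $\mc B$, then the underlying opers have a convergent subsequence.
\end{lem}

\begin{proof}
Choose a convergent sequence of opers $Z_j^0$ over the points $\Pi(Z_j)$. If the lemma fails, then along a subsequence
\[
Z_j-Z_j^0=-\tfrac12t_j^2\phi_j,\qquad t_j\to\infty,\qquad\phi_j\to\phi\in Q(\Sigma)\sm\{0\},
\]
where $\Sigma$ is the limit surface. By a theorem of Masur \cite{Ma}, a holomorphic quadratic differential on a compact surface of genus at least $2$ has closed regular trajectories in a dense set of directions. We apply this on a double cover of $X$ that has genus at least $2$ and is branched over all poles of $\phi$. We obtain a simple closed curve $c\subset\Sigma$ along which a branch of $\sqrt\phi$ has constant argument $\alpha\in(0,\pi/2)$.

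\emph{Step 1: The real locus near $c$.} Near $c$ we use the coordinate $\zeta$ with $\dd\zeta=t_j\sqrt{\phi_j}$, which is defined up to translation. In this coordinate the Schwarzian of $Z_j$ is $-\frac12+O(t_j^{-2})$. If $u$ solves \eqref{eq:ode}, then $r=2u'/u$ satisfies
\[
r'=\tfrac12(1-r^2)+O(t_j^{-2}).
\]
Along $c$ we have $\arg\dd\zeta\to\alpha$, and $\cos\alpha>0$. Hence, for fixed small $\delta$ and large $j$, the flow along $c$ points strictly into the disc $|r-1|\le\delta$, and the backward flow points strictly into the disc $|r+1|\le\delta$. So the holonomy of $c$ has an attracting and a repelling fixed point, and the corresponding solutions $u_\pm$ satisfy $2u_\pm'/u_\pm\to\pm1$ uniformly on $c$. Both fixed points lie on the invariant circle. Therefore a constant multiple $f_j$ of $u_+/u_-$ is a real chart, and
\begin{equation}\label{eq:wkb}
\frac{\dd\log f_j}{\dd\zeta}\to1
\end{equation}
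uniformly within any bounded $\zeta$-distance of $c$. In particular, the real locus $\Lambda_j$ is transverse to $c$, and the number of crossings tends to infinity.

\emph{Step 2: A bigon.} For large $j$, the number of crossings exceeds the geometric intersection number of $c$ and $\Gamma$. By the bigon criterion \cite[Sec.\,1.2]{FM}, an arc of $c$ and an arc $\ell$ of $\Lambda_j$ bound a disc in $\Sigma$. We take an innermost such disc. Its corners $x,x'$ are then consecutive crossings on $c$, and $\ell\cap c=\{x,x'\}$. Let $x''$ be the crossing next to $x$ on the side opposite to $x'$.

Normalize so that $\zeta(x)=0$ and $f_j(x)=1$. By \eqref{eq:wkb}, $f_j\to\ee^\zeta$ locally uniformly in $\C$. After replacing $(\zeta,f_j)$ by $(-\zeta,1/f_j)$ if necessary,
\[
\zeta(x'')\to\pi(\cot\alpha+\ii),\qquad\zeta(x')\to-\pi(\cot\alpha+\ii).
\]
Thus $f_j(x'')\to-L$ and $f_j(x')\to-1/L$, where $L=\ee^{\pi\cot\alpha}$. Let $\sigma$ be the arc of $\Lambda_j$ through $x'$ that $f_j$ maps onto $J=[-2L,-1/(2L)]$. It converges to a segment of the line $\Im\zeta=-\pi$, so it contains neither $x$ nor $x''$. Since the bigon is a disc in $\Sigma$, continuing $f_j$ from $x$ to $x'$ along $\ell$ gives the same germ as continuing it along $c$. We conclude that $\ell\cup\sigma$ is an arc of an edge that starts at $x$ and misses $x''$, and that $f_j$ takes every value of $J$ along it.

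\emph{Step 3: The contradiction.} Let $\Omega$ be the face containing the arc of $c$ between $x$ and $x''$. Let $F_j$ be the inverse of the covering map of $\Omega^*$, with its branch chosen near this arc. We normalize it by an element of $\PSL(2,\R)$ so that $G_j=F_j\circ f_j^{-1}$ agrees with the identity to second order at $1$.

Fix $R>1$. For large $j$, the map $f_j^{-1}$ embeds the half-annulus $\{1/R<|w|<R,\ \Im w\ge0\}$ in the bordered face. As $F_j$ is a section of the covering map there, $G_j$ is injective on the half-annulus. It sends the interior into $\HH$ and both real segments into $\Rhat$. By reflection, it is univalent on the annulus $1/R<|w|<R$. Kraus' bound on the Schwarzian of univalent maps, together with our normalization, shows that the $G_j$ form a normal family. Every limit is univalent on $\C\sm\{0\}$, hence M\"obius, hence the identity. It follows that $F_j(x'')\to-L$, so that $F_j(x'')\in J$ for large $j$.

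By Step 2 and Lemma~\ref{lem:compare}, the continuation of $F_j$ along $\ell\cup\sigma$ takes every value of $J$, and in particular the value $F_j(x'')$. Applying the covering map gives $x''\in\ell\cup\sigma$, a contradiction.
\end{proof}

It remains to prevent the invariant circle from collapsing.

\begin{prop}\label{prop:proper}
Let $Z_j\in\mc R_\Gamma$, and suppose that $\Pi(Z_j)\to(\Sigma,\theta)\in\mc B$. Then a subsequence converges in $\mc R_\Gamma$, except possibly when $\Gamma$ has no essential component and $\theta\in K\sm K^\circ$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:bounded}, we may assume that suitable developing maps of the underlying opers converge to some $f\in\mc D$. Each of them comes with an invariant circle. Along a subsequence, these circles converge to a circle or to a point. In the first case we move them to $\Rhat$ by convergent M\"obius maps, and we are done because $\widehat{\mc R}$ and $\mc R_\Gamma$ are closed.

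In the second case we may assume that the point is $\infty$. Suitable constant multiples of $\Psi_j$ then converge to $|u|^2$, where $u=(f')^{-1/2}$ solves \eqref{eq:ode}. So $|u|^2$ is single-valued on $\Sigma$. For $p\in V$, the points $\xi_p$ lie on the circles, so the limit has $\xi_p=\infty$, and $|u|^2\asymp|z|^{1+m_p/2}$ by \eqref{eq:asym}. At any other puncture, $u$ is an eigenvector of the monodromy whose eigenvalue has modulus one. Hence $\theta_p$ is real and $|u|^2\asymp|z|^{1\pm\theta_p}$.

In particular $u$ has finitely many zeros. For large $j$, the real locus $\Lambda_j$ lies in small disjoint discs around these zeros and the punctures. So $\Gamma$ has no essential component.

By Gauss--Bonnet for the flat metric $|\dd z|/|u|^2$, the orders of vanishing of $|u|^2$ on $X$ add up to $2-2g$. The order is positive at each puncture, and equals $2$ at each zero in $\Sigma$. So $g=0$, $n\ge3$, and there are no zeros in $\Sigma$. If $V$ were nonempty, it would contribute at least $2$, because $\sum m_p$ is even, and the total would exceed $2$. Therefore $V=\emptyset$ and $\sum(1\pm\theta_p)=2$, with at most one plus sign. This means that $\sum\kappa_p=2$ or $\sum\kappa_p=2\max\kappa_p$. In both cases $\theta\in K\sm K^\circ$.
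\end{proof}

\subsection{Relation to grafting}

Let $\mc R^0$ and $\mc R_\Gamma^0$ be the parts of $\mc R$ and $\mc R_\Gamma$ over the origin of $\Theta$. Here the vertices do not spiral and the free punctures are cusps. The next proof adapts the grafting constructions of \cite{Go} and \cite[Sec.\,6]{BJRW}.

\begin{prop}\label{prop:graft}
The real locus of every element of $\mc R^0$ is an essential system. If $\Gamma$ is an essential system with $m_p$ ends at each $p\in V$ and no other ends, then grafting by $\pi$ along $\Gamma$ is a continuous bijection $T_{g,n}\to\mc R^0_\Gamma$.
\end{prop}

\begin{proof}
Let $Y\in T_{g,n}$ carry its complete hyperbolic metric, and replace each component of $\Gamma$ by its geodesic representative. Parallel components give the same geodesic. For each component, insert a lune of angle $\pi$ along the geodesic. In a chart in which the geodesic is $\ii\R_+$, this inserts a half-plane and rotates one side by $w\mapsto-w$. The transition maps of the resulting structure lie in $\PGL(2,\R)$, and its real locus consists of the central lines of the lunes.

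Place a cusp $p\in V$ at $\infty$. The region between two consecutive central lines is then a half-neighborhood of $\infty$, and these regions are glued by maps $w\mapsto\pm w+b$. By Section~\ref{sub:local}, $p$ becomes a vertex with $s_p=0$. The other cusps are unchanged, so we have constructed an element of $\mc R^0_\Gamma$.

If $Y_j\to Y$, there are $(1+o(1))$-bi-Lipschitz maps $Y\to Y_j$ that respect the markings and the geodesics. They extend as product maps over the lunes, viewed as Euclidean strips or cylinders of width $\pi$. So the grafted surfaces converge in $T_{g,n}$, and their developing maps converge as well. This proves continuity.

Conversely, consider an element of $\mc R^0$. At a vertex $\Psi=O(|z|)$ by \eqref{eq:asym}, so $\rho$ is complete on every face. Hence a real chart continues to a conformal map of the universal cover of the face onto a half-plane, and this map sends the lifted edges onto disjoint open arcs of $\Rhat$.

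Each of these arcs has two distinct endpoints. Otherwise it would omit at most one point of $\Rhat$, and it would be the only lifted edge of both adjacent faces. Each of these faces would then be a disc, a monogon or a once-punctured disc, and $X$ would be a sphere with at most two punctures. In particular no face is of one of these three kinds, since the lifted edge of such a face omits at most one point. An inessential edge would enclose an innermost such face, so $\Lambda$ is essential.

Now remove from each face the open hyperbolic half-planes that face its lifted edges. What remains is a single geodesic or a hyperbolic surface with geodesic boundary. It is compact apart from its cusps and a spike at each corner. In a chart in which an edge is $\R_+$, the two removed half-planes and the edge form the lune $\Re w>0$. We collapse this lune along the circles $|w|=\text{const}$. This glues the remaining pieces isometrically to a marked hyperbolic surface $Y$.

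At a vertex placed at $\infty$, the spikes are vertical half-strips. Since $s_p=0$, we can choose the charts so that all gluings preserve $|\Im w|$. The horocycles therefore close up, and the vertex becomes a cusp. Hence $Y\in T_{g,n}$, and the two constructions are inverse to each other.
\end{proof}

We can now count the sheets.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\Gamma$ be a system with the prescribed ends, none of whose closed curves bounds a once-punctured disc. Put $\Theta_\Gamma=\Theta$ if $\Gamma$ has an essential component, and $\Theta_\Gamma=\Theta\sm K$ otherwise. This set contains the origin. It is also connected: the set on which some $\theta_p^2$ is negative is connected and misses $K$, and from any other point outside $K$ we reach it, without meeting $K$, by decreasing the smallest $\theta_p^2$.

By Propositions~\ref{prop:local} and \ref{prop:proper}, the map $\Pi|_{\mc R_\Gamma}$ is a finite covering over $T_{g,n}\times\Theta_\Gamma$, possibly an empty one. The space $T_{g,n}$ is simply connected. So by Proposition~\ref{prop:graft}, the degree is $1$ if $\Gamma$ is essential and $0$ otherwise.

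Next, let $\Gamma$ have no essential component, and suppose that $\mc R_\Gamma$ has a point over $K$. Since $\Pi$ is open and $K^\circ$ is dense in $K$, it has a point over $K^\circ$. The set $K^\circ$ is convex in the coordinates $\kappa_p$, and all $\theta_p$ are positive on it. Moreover $\Pi|_{\mc R_\Gamma}$ is a covering over $T_{g,n}\times K^\circ$, so we can deform our real oper to any exponents in $K^\circ$. As $\sum\kappa_p<2$, Gauss--Bonnet shows that $\Lambda\neq\emptyset$. By Lemmas~\ref{lem:exceptional} and \ref{lem:stable}, one fixed puncture has the smallest exponent throughout $K^\circ$. This is impossible, because $K^\circ$ is open and invariant under permutations. We have proved (i), (ii) and the last assertion of the theorem.

For (iii), note that no edge can encircle a vertex alone, since the arcs are essential. Outside the case singled out in (iii), the segment from $\theta$ to the origin lies in $\Theta_\Gamma$, and no cusp or cone point becomes a ring point along it. By Lemma~\ref{lem:stable} and Proposition~\ref{prop:graft}, no edge encircles such a puncture alone. In the remaining case $\sum\kappa_p<2$, so again $\Lambda\ne\emptyset$. The claim follows from Lemma~\ref{lem:exceptional} if all $\theta_p$ are positive, and then from Lemma~\ref{lem:stable} in general.
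\end{proof}

Combining the theorem with Proposition~\ref{prop:graft} and invariance of domain gives the following. For a Jordan curve through the punctures of a sphere, it is contained in \cite[Cor.\,6.3]{BJRW}.

\begin{cor}\label{cor:graft}
For every essential system $\Gamma$, grafting by $\pi$ along $\Gamma$ induces a homeomorphism $T_{g,n}\to T_{g,n}$.
\end{cor}

\section{Piecewise geodesic curves and Loewner energy}\label{sec:jordan}

We now specialize to $\Sigma=\Chat\sm\{z_1,\dots,z_n\}$, where $n\ge3$ and all $z_k$ are finite.

\subsection{Prescribed spiraling rates}

A Jordan curve through $z_k$ has \emph{spiraling rate} $s_k$ there if
\[
\arg(z-z_k)=s_k\log\frac1{|z-z_k|}+O(1)
\]
as $z\to z_k$ along the curve.

\begin{cor}\label{cor:jordan}
Every piecewise geodesic Jordan curve through $z_1,\dots,z_n$ has a spiraling rate at each $z_k$. For every $(s_1,\dots,s_n)\in\R^n$, each isotopy class of Jordan curves through these points, relative to the points, contains exactly one piecewise geodesic curve with these rates.
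\end{cor}

\begin{proof}
By \cite[Cor.\,4.1]{MRW}, a Jordan curve $\gamma$ is piecewise geodesic if and only if the Riemann maps of its two sides onto the two half-planes differ by a M\"obius map along each arc. In that case these maps are real charts of a projective structure on $\Sigma$ with real locus $\gamma\cap\Sigma$. Near $z_k$ the structure consists of two half-neighborhoods glued by real affine maps. By Section~\ref{sub:local}, $z_k$ is a vertex with some exponent $1+\ii s_k$, and \eqref{eq:model} shows that $s_k$ is the spiraling rate.

Conversely, suppose that the real locus of a real oper closes up to a Jordan curve through all punctures. Then $\rho$ is complete on both faces. So the real charts are Riemann maps, and the curve is piecewise geodesic. Now apply Theorem~\ref{thm:main}.
\end{proof}

By \eqref{eq:model}, the curve is $C^1$ exactly when all $s_k$ vanish. This recovers \cite[Thm.\,3.1]{BJRW}.

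\subsection{The minimal energy is a K\"ahler potential}

Relative isotopy classes of Jordan curves through $n$ ordered points, up to M\"obius maps, are the points of $T_{0,n}$. Let $I$ be the minimal Loewner energy in such a class. It is proved in \cite[Sec.\,5]{BJRW} that $I$ is $C^1$, and that the Schwarzian of the real oper of the $C^1$ piecewise geodesic curve $\gamma$ in the class is
\begin{equation}\label{eq:accessory}
q(w)=\frac12\sum_{k=1}^n\frac{\partial_kI}{w-z_k},\qquad\partial_k=\frac{\partial}{\partial z_k}.
\end{equation}
Fix the last three points, and use $z_1,\dots,z_{n-3}$ as local coordinates. Let $\phi_1,\dots,\phi_{n-3}$ be the basis of $Q(\Sigma)$ in which $\phi_k$ has residue $\delta_{jk}$ at $z_j$ for $j\le n-3$. Note that $\rho$ is now the hyperbolic metric of the two components of $\Chat\sm\gamma$.

\begin{thm}\label{thm:kahler}
The function $I$ is real analytic on $T_{0,n}$, and
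\[
\sum_{j=1}^{n-3}\partial_j\bar\partial_lI\int_\C\phi_j\overline{\phi_k}\,\rho^{-2}\,\dd A=\pi\,\delta_{kl}\qquad(1\le k,l\le n-3).
\]
In particular, $I$ is strictly plurisubharmonic.
\end{thm}

This is the counterpart of the theorem of Zograf and Takhtajan \cite{ZT} that the classical Liouville action gives a potential for the Weil--Petersson metric.

\begin{proof}
Analyticity follows from \eqref{eq:accessory} and Theorem~\ref{thm:main}(ii). By \eqref{eq:accessory}, the differential $\chi_l=\bar\partial_lq$ lies in $Q(\Sigma)$ and equals $\frac12\sum_j(\partial_j\bar\partial_lI)\phi_j$. By \eqref{eq:Psi}, the vector field
\[
W_l=\Psi\,(\partial_l\Psi)_{\bar w}-(\partial_l\Psi)\,\Psi_{\bar w}
\]
on $\Sigma$ satisfies $(W_l)_{\bar w}=-\frac12\overline{\chi_l}\,\Psi^2$.

Near $z_j$, the derivative $\partial_l$ at fixed $w$ equals the derivative $\partial_l$ at fixed $w-z_j$, minus $\delta_{jl}\partial_w$. By Lemma~\ref{lem:W}, the first part contributes $o(1)$ to $W_l$. By \eqref{eq:Psi}, the second part contributes $\delta_{jl}/4$. Stokes' theorem for $\phi_kW_l\,\dd w$ now gives
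\[
-\frac12\int_\C\phi_k\overline{\chi_l}\,\Psi^2\,\dd A=-\frac\pi4\,\delta_{kl},
\]
and complex conjugation yields the formula. The integrals converge because $\Psi=O(|w-z_j|)$. They form a Gram matrix, so the complex Hessian of $I$ is positive definite.
\end{proof}

\section{Non-uniqueness for cone angles larger than $2\pi$}\label{sec:sharp}

Finally, we show that the bound on the cone angles in Theorem~\ref{thm:main} cannot be raised. The following result applies, for example, to every sphere with at least five punctures.

\begin{thm}\label{thm:sharp}
Let $\Gamma$ be an essential simple closed curve on $\Sigma$, and let $p$ be a puncture such that the component of $\Sigma\sm\Gamma$ adjacent to $p$ is not a pair of pants. For every $N$ there is $\varepsilon>0$ with the following property. For each $\theta_p\in(1,1+\varepsilon)$, there are $N$ real opers on $\Sigma$ with pairwise distinct Schwarzians that have a cone point of angle $2\pi\theta_p$ at $p$, cusps at the other punctures, and real locus isotopic to $\Gamma$.
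\end{thm}

The idea is to start from real loci that pass through $p$, and to push them off $p$ by changing the exponent.

\begin{proof}
Drag a point of $\Gamma$ to $p$ along a simple arc. This gives an essential arc $\Gamma_0$ from $p$ to $p$. Pushing it off $p$ to one side gives $\Gamma$, and pushing it to the other side gives a closed curve $\Gamma'$. By hypothesis, some simple closed curve in $\Sigma\sm\Gamma$ intersects $\Gamma'$ essentially. Applying the powers of its Dehn twist to $\Gamma_0$, we obtain pairwise non-isotopic arcs $\Gamma_j$, $j\in\Z$, each of which has $\Gamma$ as one of its two push-offs.

By Theorem~\ref{thm:main}, there is a real oper $Z_j$ with real locus isotopic to $\Gamma_j$, with $\theta_p=1$, and with cusps elsewhere. One of its faces has a non-abelian fundamental group. So its holonomy contains a non-elementary Fuchsian group and preserves only one circle. Hence the $Z_j$ have pairwise distinct Schwarzians.

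If the local holonomy of $Z_j$ at $p$ is trivial, then by \eqref{eq:model} $Z_j$ extends to a real oper on $\Sigma\cup\{p\}$ with real locus isotopic to $\Gamma$. By uniqueness on $\Sigma\cup\{p\}$, this happens for at most one $j$. We discard it, so that the local holonomy is parabolic.

We return to the proof of Proposition~\ref{prop:local}. Near a pair $(C,\xi)$ with $C$ parabolic, forgetting $\xi$ identifies $\mc C_p$ with the surface $\{\tr C=2\cos\pi\theta_p\}$ for $\theta_p=1$, compatibly with complex conjugation. These surfaces form an analytic family for real $\theta_p$ near $1$, and we proved transversality at $\theta_p=1$. By the implicit function theorem, $Z_j$ belongs to an analytic family $Z_{j,\tau}$ of real opers on $\Sigma$ with $\theta_p=1+\tau$ and cusps elsewhere.

Choose real charts $f_\tau$ near $p$ whose limits $\xi_\tau$ are finite. The local holonomy lies in $\PSL(2,\R)$, so its derivative is $(a_\tau w+b_\tau)^{-2}$ with $a_\tau,b_\tau$ real and continuous in $\tau$. Moreover $a_0\ne0$, as the only fixed point for $\tau=0$ is finite. The multiplier at $\xi_\tau$ is $\ee^{2\pi\ii\tau}$, so
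\[
a_\tau\xi_\tau+b_\tau=\pm\ee^{-\pi\ii\tau}.
\]
Thus $\Im\xi_\tau$ changes sign with $\tau$, and $p$ is a cone point for small $\tau\neq0$.

By \eqref{eq:asym}, $f_\tau=\xi_\tau+k_\tau z^{1+\tau}(1+o(1))$ uniformly in $\tau$, with $k_0\ne0$. Fix a small disc around $p$, and let $L_\pm$ be its radii on which $k_0z\in\pm\ii\R_+$. For $\tau=0$, the real locus crosses the disc in one arc, which separates $L_+$ from $L_-$ and is transverse to the boundary circle. For small $\tau$, the real locus still meets this circle in two points. If $\pm\Im\xi_\tau>0$, then $\pm\Im f_\tau>0$ on $L_\pm$, so the real locus misses $L_\pm$. It has no closed component in the disc slit along $L_\pm$, because $\Im f_\tau$ is harmonic there. So it crosses the disc in a single arc that avoids $L_\pm$.

The two signs of $\tau$ therefore give the two push-offs of $\Gamma_j$, and one of these is $\Gamma$. For $\tau<0$ the cone angle is smaller than $2\pi$. Since the limits $Z_j$ are distinct, Theorem~\ref{thm:main} shows that negative $\tau$ gives $\Gamma$ for at most one $j$. For all other $j$, the real locus of $Z_{j,\tau}$ is isotopic to $\Gamma$ for small $\tau>0$. Any $N$ of these families prove the theorem.
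\end{proof}

\end{document}
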